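\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,latexsym}

\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ol}{\overline}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}

\subjclass[2020]{Primary: 22E40; Secondary: 20E28; 20H05}
\keywords{Thin group, Arithmetic group, Maximal subgroup, Symplectic group}

\begin{document}
\title[Finitely generated maximal thin subgroups]{Finitely Generated Maximal Thin Subgroups of $\Sp_4(\Z)$ and $\SL_n(\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Seven of the fourteen hypergeometric monodromy groups of Calabi-Yau threefolds are arithmetic subgroups of $\Sp_4$, and the other seven are thin. In this article, we ask how close a finitely generated thin group can come to being arithmetic, and we show that it can be a maximal subgroup. Every subgroup of finite index in $\Sp_4(\Z)$, or in $\SL_n(\Z)$ with $n\geq4$, has infinitely many pairwise non-isomorphic finitely presented maximal subgroups of infinite index. For these groups, this answers a question left open by the work of Margulis and Soifer.
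\end{abstract}
\maketitle

\section{Introduction}
Let $G$ be either the group $\Sp_4(\Omega)$ of a non-degenerate integral symplectic form $\Omega$ on $\Z^4$, or the group $\SL_n$ with $n\geq4$. Following \cite{Sa}, a Zariski dense subgroup of $G(\Z)$ is said to be {\it arithmetic} if its index is finite, and {\it thin} if its index is infinite.

The 14 hypergeometric monodromy groups of Calabi-Yau threefolds show how delicate this distinction is. Each is generated by two companion matrices, one of which is the same in all cases. Singh and Venkataramana \cite{SV} prove that three of them are arithmetic, Singh \cite{Si} proves this for four more, and Brav and Thomas \cite{BT} prove that the other seven are thin. Thinness is proved by finding convex cones on which the generators play ping-pong. Arithmeticity is proved by finding enough unipotent elements.

One would like to know where the first behaviour stops and the second begins. The sharpest form of the question is this: is there a finitely generated thin subgroup of $G(\Z)$ which generates the whole of $G(\Z)$ as soon as {\it any} further element is added? A maximal subgroup of infinite index maps onto every finite quotient, and is therefore thin. So we are asking whether $G(\Z)$ has a finitely generated maximal subgroup of infinite index.

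Margulis and Soifer \cite{MS}, answering a question of Platonov, prove that maximal subgroups of infinite index exist in every finitely generated linear group which is not virtually solvable. Their subgroups come from Zorn's lemma, and little is known about their structure. Aka, Gelander and Soifer \cite{AGS} show that some maximal subgroups of $\SL_n(\Z)$ are not finitely generated, and Gelander and Meiri \cite{GM} show that there are continuously many maximal subgroups. The question whether one of infinite index can be finitely generated is discussed in \cite{AGS} and in the survey \cite{GGS}, and to our knowledge it has remained open. We prove the following theorem.

\begin{theorem}\label{maintheorem}
Let $\Lambda$ be a subgroup of finite index in $\Sp_4(\Omega)(\Z)$, or in $\SL_n(\Z)$ with $n\geq4$. Then $\Lambda$ has infinitely many pairwise non-isomorphic maximal subgroups of infinite index which are finitely presented.
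\end{theorem}

This applies to $\Sp_4(\Z)$ and $\SL_n(\Z)$ themselves, and to the seven arithmetic monodromy groups of \cite{SV,Si}. We also determine the structure of our maximal subgroups. Put
\[d=3\ \mbox{ if }\ G=\Sp_4(\Omega),\qquad d=n-1\ \mbox{ if }\ G=\SL_n,\]
and let $\Hy^d$ be the real hyperbolic space of dimension $d$.

\begin{theorem}\label{precise}
Let $\Lambda$ be a subgroup of finite index in $G(\Z)$. There is a thin subgroup $\Gamma\subset\Lambda$ with the following properties.
\begin{enumerate}
\item $\Gamma$ maps onto every finite quotient of $\Lambda$.
\item $\Gamma$ is isomorphic to a non-uniform lattice in $\mathrm{Isom}(\Hy^d)$.
\item If $\Delta$ is a group with $\Gamma\subset\Delta\subsetneq\Lambda$, then $\Gamma$ has finite index in $\Delta$.
\end{enumerate}
\end{theorem}

Our source of arithmeticity is the following theorem of Venkataramana (\cite[Theorem 3.5]{Ve}; cf. \cite[Remark 1.5]{Si}).

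\begin{theorem}\label{venky}
Let $\Delta\subset G(\Z)$ be Zariski dense. Suppose that, for some $\Q$-split maximal torus and some ordering of the roots, $\Delta$ meets non-trivially the root group of the highest root and that of a second highest root. Then $\Delta$ has finite index in $G(\Z)$.
\end{theorem}

\begin{rmk}\label{forms}
We need two special cases. The hypothesis holds in $\Sp_4$ if $\Delta$ contains a lattice in the three-dimensional unipotent radical of the stabilizer of a rational Lagrangian plane. It holds in $\SL_n$ if $\Delta$ contains two transvections $1+e\otimes\ell$ and $1+e\otimes\ell'$, where the linear forms $\ell,\ell'$ are independent.
\end{rmk}

\begin{rmk}
The proof goes as follows. We glue pieces of rational Lorentz cones along rational walls, and we define $\Gamma$ as the symmetry group of the resulting tree of pieces. It contains a unipotent group $\Z^{d-1}$ fixing an integral vector $e$. Let $\Delta$ be a thin group containing $\Gamma$. By Theorem \ref{venky}, no element of $\Delta$ with an eigenvalue greater than $1$ fixes a vector of $\Delta e$. On the other hand, a rational hyperplane which cuts one of the pieces is fixed by such an element of $\Gamma$. This gives a system of inequalities for the vectors of $\Delta e$. A descent on integral vectors then shows that $\Delta e$ is a finite union of $\Gamma$-orbits.
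\end{rmk}

\begin{rmk}
The construction of $\Gamma$ combines the bending of Johnson and Millson \cite{JM} with the gluing of Gromov and Piatetski-Shapiro \cite{GPS}. Ballas and Marquis \cite{BM} prove the convexity of bent hyperbolic manifolds of finite volume, and Ballas and Long \cite{BL} and Ballas \cite{Ba} use bending to construct thin groups. The way we make $\Gamma$ profinitely dense is that of \cite{MS,SoV}. Venkataramana's results were applied to maximal subgroups in \cite{GM}. Lemma \ref{descent} is analogous to Filip's description \cite{Fi} of the rational points on the limit curves of the seven thin monodromy groups. The new point is property (3) of Theorem \ref{precise}, obtained together with (1).
\end{rmk}

\begin{rmk}
The proof needs $d\geq3$, so it does not cover $\SL_3(\Z)$. It also does not decide whether the seven thin monodromy groups of \cite{BT} are maximal in their congruence closures.
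\end{rmk}

\section{Proof of Theorems \ref{maintheorem} and \ref{precise}}
We fix $G$ and $\Lambda$, and we write $\Lambda(m)$ for the kernel of reduction modulo $m$ on $\Lambda$. We treat both groups at once, using an absolutely irreducible rational representation $V$ with an invariant lattice $V_\Z$.

In the {\it linear case}, $G=\SL_n$, we take $V=\Q^n$ and $V_\Z=\Z^n$. In the {\it symplectic case}, $G=\Sp_4(\Omega)$, we let $V$ be the five-dimensional summand of $\wedge^2\Q^4$, and we put $V_\Z=V\cap\wedge^2\Z^4$. Then $G$ preserves a $\Q$-split integral symmetric bilinear form $\phi$ of signature $(3,2)$ on $V$. The map $G\to\SO(\phi)$ is an isogeny with kernel $\{\pm1\}$, and it carries $\Lambda$ onto an arithmetic group. The isotropic lines of $V$ correspond to the Lagrangian planes of $\Q^4$.

A bar denotes closure in $V_\R$. We call an element of $\Lambda$ {\it loxodromic} if it has a real eigenvalue greater than $1$ on $V$.

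\subsection{Lorentz cones and their walls}
A {\it Lorentz cone} is a triple $\cc=(q,L,C)$ of the following kind. In the linear case, $L=V$ and $q$ is any rational symmetric bilinear form of signature $(d,1)$. In the symplectic case, $q=\phi$ and $L\subset V$ is any rational hyperplane of signature $(3,1)$. In both cases, $C$ is one of the two components of $\{y\in L_\R: q(y,y)<0\}$. The group $\Lambda$ acts on the set of Lorentz cones. We identify $\{y\in C:q(y,y)=-1\}$ with $\Hy^d$.

We will often use that $C$ is self-dual: a vector $y\in L_\R$ lies in $\ol C$ if and only if $q(\xi,y)\leq0$ for all $\xi\in C$. Moreover, two non-zero vectors of $\ol C$ are orthogonal only if they are isotropic and proportional.

Let $E\subset L$ be a rational subspace of dimension $k+1$ whose real span meets $C$, and let $\Lambda'$ have finite index in $\Lambda$. Consider the elements of $\Lambda'$ which preserve $\cc$ and act trivially on $E^\perp$. If $k\geq2$, they act on $\Hy^k$ as a lattice \cite{BHC}, so some of them are loxodromic. By Pell's equation, some of them are loxodromic also when $k=1$ and $q|_E$ is anisotropic over $\Q$. From now on we use the same letter for a rational subspace and its real span.

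A {\it wall} of $\cc$ is a rational hyperplane $W$ of $L$ which meets $C$. We have $V=W\oplus W^\perp$, where $W^\perp$ is a positive line in the linear case and a plane of signature $(1,1)$ in the symplectic case. We write $y_W$ for the component of $y$ in $W$. The set $\{z\in W^\perp:q(z,z)>0\}$ has two components. Their closures $Q$ and $-Q$ are the {\it sides} of $W$.

A side $Q$ contains exactly one vector $w\in L$ with $q(w,w)=1$, which we call its {\it normal}. It determines the half-space $H=\{y\in C:q(y,w)>0\}$. We have
\[Q=\{xw+tu: |t|\leq x\},\]
where $u=0$ in the linear case, and where $u\in L^\perp$ satisfies $q(u,u)=-1$ in the symplectic case. We define a closed convex cone
\[K(W,Q)=\ol{C\cap W}+Q.\]

\begin{lemma}\label{wedge}
With this notation, the following hold.
\begin{enumerate}
\item[(a)] $\ol H\subset K(W,Q)$.
\item[(b)] $q(\xi,y)\leq0$ for $\xi\in K(W,-Q)$ and $y\in K(W,Q)$.
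\item[(c)] Let $W_1,W_2$ be walls which are disjoint in $C$, with sides $Q_1,Q_2$ such that $H_2\subset H_1$. Then
\[w_2=sw_1+\eta,\qquad s\geq1,\quad 0\neq\eta\in\ol{C\cap W_1},\]
and $K(W_2,Q_2)\subset K(W_1,Q_1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $y\in\ol H$ and $\xi\in C\cap W$ we have $q(\xi,y_W)=q(\xi,y)\leq0$. Hence $y_W\in\ol{C\cap W}$, which gives (a). Part (b) holds because $q\leq0$ on pairs of vectors of $\ol{C\cap W}$, and $q\geq0$ on pairs of vectors of $Q$.

For (c), write $w_2=sw_1+\eta$ with $\eta\in W_1$. For $\xi\in C\cap W_1$ we have $q(\xi,\eta)=q(\xi,w_2)<0$, so $0\neq\eta\in\ol{C\cap W_1}$ and $s^2=1-q(\eta,\eta)\geq1$. For $\xi\in C\cap W_2$ we have $s\,q(\xi,w_1)=-q(\xi,\eta)>0$ and $q(\xi,w_1)>0$, so $s\geq1$. It follows that $Q_2\subset K(W_1,Q_1)$. Finally, $\ol{C\cap W_2}\subset\ol{H_1}\subset K(W_1,Q_1)$ by (a).
\end{proof}

Two Lorentz cones $\cc$ and $\cc'$ are {\it adjacent along $W$} if $W$ is a wall of both, the forms $q$ and $q'$ agree on $W\times V$, and $C\cap W=C'\cap W$. In that case $W^\perp$, the sides of $W$ and the cones $K(W,\pm Q)$ are the same for $\cc$ and $\cc'$.

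\begin{lemma}\label{chain}
Any two Lorentz cones are joined by a finite sequence of Lorentz cones in which consecutive terms are adjacent.
\end{lemma}
\begin{proof}
Let $\mathcal R$ be the space of triples $(q,L,C)$ as above, without the requirement of rationality. It is homogeneous under the identity component of $\GL_n(\R)$, resp. of $\SO(3,2)$, so it is connected. Lorentz cones are dense in it. It is therefore enough to show that every $(q,L,C)\in\mathcal R$ has a neighbourhood in which any two Lorentz cones can be joined.

In the linear case, choose rational linear forms $\ell_1,\ldots,\ell_k$ whose kernels meet $C$, and whose squares form a basis of the space of quadratic forms. This is possible because the first condition is open. Two rational forms $q',q''$ near $q$ satisfy $q''=q'+\sum c_j\ell_j^2$ with small rational $c_j$. The partial sums, with their cones near $C$, form the required sequence. The walls are the kernels of the $\ell_j$.

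In the symplectic case, choose a Lorentz cone $(\phi,L',C')$ such that $L'\neq L$ and $C'\cap C\neq\emptyset$. This is an open condition on both triples. So every Lorentz cone $(\phi,L'',C'')$ near $(\phi,L,C)$ is adjacent to $(\phi,L',C')$ along $L'\cap L''$.
\end{proof}

\subsection{Construction of the group $\Gamma$}
A {\it cusp} of a Lorentz cone is a primitive vector of $V_\Z$ which lies in $\ol C\setminus C$. We fix a Lorentz cone $\cc_0=(q_0,L_0,C_0)$ with $q_0$ integral, which has a cusp $e$. We put
\[f=q_0(e,\cdot)\in V^*.\]

A {\it gluing graph} is a finite connected graph with a base vertex $0$ and the following data. Each vertex $i$ carries a Lorentz cone $\cc_i=(q_i,L_i,C_i)$, the base vertex carrying $\cc_0$. Each oriented edge $\alpha$ from $i$ to $j$ carries a wall $W_\alpha$ of $\cc_i$, a side $Q_\alpha$ of this wall, and an element $t_\alpha\in\Lambda$. Let $H_\alpha\subset C_i$ be the corresponding half-space, and let $\alpha'$ be the reversed edge. We require two conditions.
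\begin{enumerate}
\item[(G1)] The cone $t_\alpha\cc_j$ is adjacent to $\cc_i$ along $W_\alpha$, and
\[t_{\alpha'}=t_\alpha^{-1},\qquad t_\alpha W_{\alpha'}=W_\alpha,\qquad t_\alpha Q_{\alpha'}=-Q_\alpha.\]
\item[(G2)] For distinct oriented edges $\alpha,\beta$ starting at the same vertex, $\ol{H_\alpha}\cap\ol{H_\beta}=\{0\}$. For $\alpha$ starting at $0$, we have $e\notin\ol{H_\alpha}$.
\end{enumerate}
The products $t_{\alpha_1}\cdots t_{\alpha_k}$ along the closed paths based at $0$ form a subgroup of $\Lambda$, the {\it loop group}.

\begin{lemma}\label{graph}
There is a gluing graph whose loop group is Zariski dense and maps onto every finite quotient of $\Lambda$.
\end{lemma}
\begin{proof}
We first show that, given $g\in\Lambda$ and $m\geq1$, any gluing graph can be enlarged so that its loop group meets $g\Lambda(m)$. By Lemma \ref{chain}, join $\cc_0$ to $g\cc_0$ by a sequence of $k\geq1$ adjacencies. Attach a circuit of length $k$ at the base vertex, and label its other vertices by the intermediate cones. Put $t_\alpha=1$ on the first $k-1$ edges and $t_\alpha=g$ on the last. The walls of the sequence, with any choice of sides, give data satisfying (G1).

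Now choose, for each new oriented edge $\alpha$ starting at a vertex $i$, an element $\lambda_\alpha\in\Lambda(m)$ preserving $\cc_i$. Replace
\[(W_\alpha,\,Q_\alpha,\,t_\alpha)\quad\mbox{by}\quad(\lambda_\alpha W_\alpha,\ \lambda_\alpha Q_\alpha,\ \lambda_\alpha t_\alpha\lambda_{\alpha'}^{-1}).\]
This preserves (G1), and it does not change $t_\alpha$ modulo $m$. The element $\lambda_\alpha$ ranges over a lattice in $\mathrm{Isom}(\Hy^d)$. In a lattice, the pairs of fixed points of loxodromic elements are dense in $\partial\Hy^d\times\partial\Hy^d$. So $\lambda_\alpha$ can be chosen to move $H_\alpha$ into an arbitrarily small neighbourhood of any given point of $\partial\Hy^d$. Treating the new edges one at a time, we obtain (G2) without changing the old edges.

Fix a prime $p$. The closure of $\Lambda$ in $G(\Z_p)$ has an open Frattini subgroup. Hence there is a power $m_1$ of $p$ such that every subgroup of $\Lambda$ mapping onto $\Lambda/\Lambda(m_1)$ is $p$-adically dense in $\Lambda$, and so is Zariski dense. Starting from a single vertex, we attach one circuit for each class of $\Lambda/\Lambda(m_1)$.

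By strong approximation \cite{MVW,We}, the closure of the resulting loop group in $G(\widehat\Z)$ is open. So it contains $\Lambda(m_2)$ for some $m_2$. We attach one more circuit for each class of $\Lambda/\Lambda(m_2)$. The loop group now maps onto $\Lambda/\Lambda(m)$ for every $m$. By the congruence subgroup property \cite{BMS}, it maps onto every finite quotient of $\Lambda$.
\end{proof}

We fix such a gluing graph. For an edge $\alpha$ starting at $i$, let $r_\alpha$ be a primitive vector of $V_\Z$ spanning $L_i\cap W_\alpha^\perp$. Choose an integer $D\geq1$ such that every $Dq_i$ is integral on $V_\Z$.

Let $(q,L,C)$ be a $\Lambda$-translate of one of the $\cc_i$, let $y\in\Hy^d$, let $\xi,\xi'$ be cusps, and let $r\in L$ be orthogonal to $y$. The Cauchy-Schwarz inequality in $L\cap y^\perp$ gives
\[|q(\xi,\xi')|\leq2|q(y,\xi)|\,|q(y,\xi')|,\qquad |q(\xi,r)|\leq|q(y,\xi)|\,q(r,r)^{1/2}.\]
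If $r$ is integral, the left hand sides lie in $D^{-1}\Z$. We can therefore fix $\epsilon>0$ such that the horoballs
\[B_\xi=\{y\in\Hy^d:|q(y,\xi)|<\epsilon\}\]
have the following property.
\begin{enumerate}
\item[(H)] Distinct cusps have horoballs with disjoint closures. Suppose that a wall has an integral normal vector $r\in L$ whose square $q(r,r)$ is at most the largest of the numbers $q_i(r_\alpha,r_\alpha)$. Then this wall meets $B_\xi$ only if it contains $\xi$.
\end{enumerate}

For an integer $N\geq3$, let $\Lambda_i$ be the stabilizer of $\cc_i$ in $\Lambda(N)$. It acts faithfully on $\Hy^d$, as a lattice. Let $\mathcal W_i$ be the set of walls $\lambda W_\alpha$, where $\lambda\in\Lambda_i$ and $\alpha$ starts at $i$. A compact subset of $\Hy^d$ meets only finitely many walls having an integral normal vector of bounded square. So $\mathcal W_i$ is locally finite. The components of the complement of these walls in $C_i$ are called {\it chambers}.

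\begin{lemma}\label{level}
If $N$ is large enough, the following hold for every vertex $i$.
\begin{enumerate}
\item[(a)] Distinct walls of $\mathcal W_i$ are disjoint in $C_i$, and distinct edges $\alpha$ give distinct orbits $\Lambda_iW_\alpha$.
\item[(b)] An element of $\Lambda_i$ which preserves $W_\alpha$ acts trivially on $W_\alpha^\perp$. It preserves every Lorentz cone adjacent to $\cc_i$ along $W_\alpha$.
\item[(c)] There is a chamber $X_i$ which borders every $W_\alpha$ starting at $i$, on the side $-Q_\alpha$. Moreover $B_e\subset X_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $\lambda,\mu\in\Lambda_i$ we have $Dq_i(\lambda r_\alpha,\mu r_\beta)\equiv Dq_i(r_\alpha,r_\beta)\pmod N$. For large $N$ this gives
\[q_i(\lambda r_\alpha,\mu r_\beta)^2\geq q_i(r_\alpha,r_\beta)^2\geq q_i(r_\alpha,r_\alpha)\,q_i(r_\beta,r_\beta),\]
and by (G2) the second inequality is strict when $\alpha\neq\beta$. Two distinct walls which meet in $C_i$ satisfy the opposite strict inequality. This proves (a).

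If $\lambda W_\alpha=W_\alpha$, then $\lambda$ acts by signs on the rational line $\Q r_\alpha$ and on $L_i^\perp$. The signs are $+1$ because $N\geq3$. So $\lambda$ is trivial on $W_\alpha^\perp$. As it also preserves $q_i|_{W_\alpha}$ and $C_i\cap W_\alpha$, we get (b).

For (c), choose, independently of $N$, a compact convex set $Z_i\subset\Hy^d$ with non-empty interior which is disjoint from the $H_\alpha$ and meets every $W_\alpha$. For $i=0$ we also let it meet $B_e$. Only finitely many integral vectors with the same square as some $r_\alpha$ are normal to a wall meeting $Z_i$. Since $\lambda r_\alpha\equiv r_\alpha\pmod N$, for large $N$ the $W_\alpha$ are the only walls of $\mathcal W_i$ meeting $Z_i$. Let $X_i$ be the chamber containing the interior of $Z_i$.

Finally, $q_0(e,\lambda r_\alpha)\equiv q_0(e,r_\alpha)\not\equiv0\pmod N$ for large $N$, by (G2). So no wall of $\mathcal W_0$ contains $e$. By (H), none meets $B_e$, and $B_e\subset X_0$.
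\end{proof}

We fix such an $N$. A {\it marked cone} is a pair $(i,g\Lambda_i)$ with $g\in\Lambda$. It has the Lorentz cone $g\cc_i$, the system of walls $g\mathcal W_i$, and the corresponding chambers. Its stabilizer $g\Lambda_ig^{-1}$ consists of the elements of $\Lambda(N)$ which preserve $g\cc_i$.

Each wall of this marked cone equals $gW_\alpha$ for a unique edge $\alpha$, from $i$ to $j$ say, and a suitable representative $g$ of the coset. We define the marked cone {\it across} this wall to be $(j,gt_\alpha\Lambda_j)$. It does not depend on the representative, because $t_\alpha^{-1}\lambda t_\alpha\in\Lambda_j$ for every $\lambda\in\Lambda_i$ preserving $W_\alpha$, by Lemma \ref{level}(b). By (G1), the two cones are adjacent along $gW_\alpha=gt_\alpha W_{\alpha'}$, and crossing this wall twice brings us back.

A {\it tile} is a marked cone together with one of its chambers. We denote a tile by its chamber $X$, and its form by $q_X$. Let $W$ be a wall bordering $X$; since walls are disjoint, $C\cap W\subset\ol X$. The {\it neighbour} of $X$ across $W$ is the tile of the marked cone across $W$ which borders $W$ on the side opposite to $X$. In this way the tiles become the vertices of a graph on which $\Lambda$ acts. We define
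\[\T=\mbox{the connected component of }X_0,\qquad\Gamma=\{\gamma\in\Lambda:\gamma\T=\T\}.\]
From now on, all tiles belong to $\T$.

An element of $\Lambda$ which maps some tile of $\T$ to a tile of $\T$ lies in $\Gamma$. Every tile borders a wall, so $\Gamma$ has finitely many orbits on $\T$. By Lemma \ref{level}(c) and (G1), the neighbour of $X_i$ across $W_\alpha$ is $t_\alpha X_j$. Hence $\Gamma$ contains the loop group. Thus $\Gamma$ is Zariski dense and has property (1) of Theorem \ref{precise}.

\subsection{Thinness and structure of $\Gamma$}
Let $\mathcal C\subset V_\R$ be the closed convex cone generated by the chambers of all the tiles.

\begin{lemma}\label{thin}
The graph $\T$ is a tree. We have $f\leq0$ on $\mathcal C$, the cone $\mathcal C$ contains no affine line, and $\Gamma$ is thin.
\end{lemma}
\begin{proof}
Consider a path without backtracking from a tile $X$ to a tile $X'$. Let it cross the walls $W_1,\ldots,W_k$, where $k\geq1$, and let $Q_j$ be the side of $W_j$ in the direction of travel. Applying Lemma \ref{wedge}(c) in each intermediate tile, and Lemma \ref{wedge}(a) at the two ends, we get
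\[X'\subset K(W_k,Q_k)\subset\cdots\subset K(W_1,Q_1),\qquad X\subset K(W_1,-Q_1).\]
Since $X\not\subset W_1$, it follows that $X'\neq X$. So $\T$ is a tree. Taking $X=X_0$, whose closure contains $e$, we get $f\leq0$ on $X'$ from Lemma \ref{wedge}(b). This also holds on $X_0$ itself, and hence on $\mathcal C$.

The subspace $\mathcal C\cap-\mathcal C$ is contained in $\ker f$ and is invariant under the Zariski dense group $\Gamma$. So it is zero, and $\mathcal C$ contains no affine line. For the same reason, $\mathcal C$ spans $V_\R$.

The group $\Lambda$ contains a non-trivial transvection $\tau$. On $V$ we have $\tau\neq1$ and $(\tau-1)^2=0$, in both cases. If $\tau$ preserved $\mathcal C$, then $\mathcal C$ would contain $y+\R(\tau y-y)$ for every $y\in\mathcal C$, which is impossible. So $\Gamma\neq\Lambda$. By property (1), $\Gamma$ has infinite index.
\end{proof}

Let $\Xi\subset V_\Z$ be the set of all cusps $\xi$ such that $\xi\in\ol X$, where $X$ runs over the tiles and $\xi$ is a cusp of the Lorentz cone of $X$.

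\begin{lemma}\label{lattice}
The group $\Gamma$ is isomorphic to a non-uniform lattice in $\mathrm{Isom}(\Hy^d)$. It has finitely many orbits on $\Xi$, and the stabilizer in $\Gamma$ of each $\xi\in\Xi$ contains a copy of $\Z^{d-1}$.
\end{lemma}
\begin{proof}
For each tile $X$, the set $\{y\in\ol X:q_X(y,y)=-1\}$ is a convex subset of $\Hy^d$ with totally geodesic boundary. Neighbouring tiles have the same form on their common wall. Gluing these sets along the tree $\T$ therefore gives a simply connected hyperbolic manifold $Y$. The group $\Gamma$ acts on $Y$ by isometries. It has finitely many orbits of tiles, and the stabilizer of a tile is the stabilizer of its chamber in the lattice $g\Lambda_ig^{-1}$. So the action is faithful and properly discontinuous, and it has finite covolume.

We check that $Y$ is complete. On a tile, put $h(y)=|q_X(y,\xi)|$ if $y$ lies in a horoball $B_\xi$, and $h(y)=\epsilon$ if it lies in none. By (H), a horoball which meets a wall has its cusp in that wall. So neighbouring tiles give the same value of $h$, and the same $\xi$, on their common wall. The function $\log h$ is $\Gamma$-invariant and $1$-Lipschitz on $Y$. By reduction theory for the $\Lambda_i$, each set $\{h\geq c\}$ with $c>0$ is compact modulo $\Gamma$. A Cauchy sequence stays in such a set, so it converges. Hence $Y$ is isometric to $\Hy^d$, and $\Gamma$ is a lattice. It is non-uniform because $\inf h=0$.

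On each component of $\{h<\epsilon\}$ the vector $\xi$ is constant, and $\log h$ is a Busemann function. So these components are disjoint horoballs of $Y$, each labelled by a vector of $\Xi$. Every vector of $\Xi$ occurs as a label, because chambers are convex. As $\{h\geq\epsilon\}$ is compact modulo $\Gamma$, the components form finitely many orbits, and the stabilizer of each acts cocompactly on its boundary horosphere. This stabilizer fixes the label, and by Bieberbach's theorem it contains $\Z^{d-1}$.
\end{proof}

This proves property (2) of Theorem \ref{precise}.

\subsection{A descent on integral vectors}
\begin{lemma}\label{descent}
Let $y\in V_\Z$, and in the symplectic case suppose that $\phi(y,y)=0$. Assume that
\begin{equation}\label{signs}
q_X(\xi,y)\leq0\quad\mbox{for every tile $X$ and every }\xi\in\ol X.
\end{equation}
Then $y\in\ol X$ for some tile $X$.
\end{lemma}
\begin{proof}
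Let $X$ be a tile, with Lorentz cone $(q,L,C)$. Write $y=y_L+tu$ with $y_L\in L$, where $t=0$ in the linear case. For a wall bordering $X$, we call the side away from $X$, and its normal, {\it outward}. There are two possibilities.

Suppose first that $q(y,w)\leq0$ for every outward normal $w$. We claim that $y\in\ol X$. Assume that $y_L\notin\ol C$, and choose $y'\in X$ not proportional to $y_L$. The segment from $y'$ to $y_L$ contains a non-zero isotropic vector $\xi=(1-c)y'+cy_L$ of $\ol C$, with $0<c<1$. It satisfies the inequalities of all the walls of $X$, so $\xi\in\ol X$. From $q(\xi,\xi)=0$ and $q(\xi,y')<0$ we get $q(\xi,y)>0$, contrary to (\ref{signs}). Therefore $y_L\in\ol C$, and so $y_L\in\ol X$. In the symplectic case, $0=q(y_L,y_L)-t^2$ forces $t=0$. This proves the claim.

Suppose next that $x=q(y,w)>0$ for the outward normal $w$ of some wall $W$, with outward side $Q$. Applying (\ref{signs}) to $\xi\in C\cap W$ gives $y_W\in\ol{C\cap W}$. In the symplectic case, $0=q(y_W,y_W)+x^2-t^2$ gives $|t|\leq x$. So $y\in K(W,Q)$ in both cases. We then move to the neighbour of $X$ across $W$, and repeat. Since $y\in K(W,Q)$, the next move cannot be back across $W$.

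It remains to show that this process stops. If it does not, it crosses an infinite sequence of walls $W_1,W_2,\ldots$. Put $y_j=y_{W_j}$, and let $a_j\leq0$ be the square of $y_j$ for the form on $W_j$. Up to the action of $\Lambda$, there are only finitely many possibilities for the decomposition $V=W_j\oplus W_j^\perp$ and for the form on $W_j$. As $y$ is integral, there is an integer $R\geq1$ such that
\[y_j\in R^{-1}V_\Z\quad\mbox{and}\quad a_j\in R^{-1}\Z\qquad\mbox{for all }j.\]

We compute in the tile between $W_j$ and $W_{j+1}$. Let $w,w'$ be the normals of these two walls in the direction of travel, and put $x=q(y,w)$ and $x'=q(y,w')>0$. Then
\[y_L=y_j+xw=y_{j+1}+x'w'.\]
By Lemma \ref{wedge}(c), $w'=sw+\eta$ with $s\geq1$ and $0\neq\eta\in\ol{C\cap W_j}$. Also $q(y_{j+1},w)\geq0$, because $y_{j+1}\in\ol{C\cap W_{j+1}}$. Hence
\begin{equation}\label{monotone}
x=q(y_{j+1},w)+sx'\geq x',\qquad a_{j+1}-a_j=x^2-x'^2\geq0.
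\end{equation}
So the sequence $a_j$ is non-decreasing. Being bounded above and contained in $R^{-1}\Z$, it is eventually constant.

When $a_{j+1}=a_j$, (\ref{monotone}) gives $x=x'$, $s=1$ and $q(y_{j+1},w)=0$. It follows that
\[y_j=y_{j+1}+x\eta,\qquad q(y_{j+1},\eta)=q(y_{j+1},w'-w)=0.\]
The vectors $y_{j+1}$ and $\eta$ lie in $\ol C$ and are orthogonal, so $y_{j+1}\in\R_{\geq0}\,\eta$. Therefore $y_j\neq0$ and $y_{j+1}=c_jy_j$ with $0\leq c_j<1$. This cannot hold for all large $j$ in the lattice $R^{-1}V_\Z$.
\end{proof}

\subsection{The stabilizer of $e$ in a larger group}
From now on, $\Delta$ is a group with $\Gamma\subset\Delta\subsetneq\Lambda$. It is Zariski dense, and by property (1) it has infinite index. So $\Delta$ contains neither of the configurations of Remark \ref{forms}.

We write $v\otimes\ell$ for the map $y\mapsto\ell(y)v$. For $v\in\ker f$, put
\[\nu(v)=v\otimes f-e\otimes q_0(v,\cdot).\]
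These endomorphisms of $V$ commute, and they depend only on $v$ modulo $e$. They satisfy
\begin{equation}\label{square}
\nu(v)^2=-q_0(v,v)\,e\otimes f,\qquad\nu(v)^3=0.
\end{equation}
Let $P=(L_0\cap\ker f)/\Q e$. It has dimension $d-1$, and $q_0$ is positive definite on it. For $v\in P$, the map $\exp\nu(v)$ preserves $\cc_0$ and fixes $e$, and some power of it is induced by an element of $\Lambda_0$. Let $U\cong\Z^{d-1}$ be the group of elements of $\Lambda_0$ which act as $\exp\nu(v)$ with $v\in P$. It preserves $B_e\subset X_0$, so $U\subset\Gamma$.

\begin{lemma}\label{stabilizer}
Let $\Delta_e$ be the stabilizer of $e$ in $\Delta$. In the symplectic case, $U$ has finite index in $\Delta_e$. In the linear case, $U$ and the elements of $\Delta$ of the form $1+c\,e\otimes f$ generate a subgroup of finite index in $\Delta_e$. In both cases, no loxodromic element of $\Delta$ fixes an element of $\Delta e$ or of $\Delta f$.
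\end{lemma}
\begin{proof}
In the symplectic case, the maps $\exp\nu(v)$ with $v\in\ker f/\Q e$ form the three-dimensional unipotent radical of the stabilizer of $\Q e$. For $\gamma\in\Delta_e$ we have $\gamma\nu(v)\gamma^{-1}=\nu(\gamma v)$. By Remark \ref{forms}, the elements of $\Delta$ in this radical all have $v\in P$, and hence $\gamma P=P$. So $\Delta_e$ preserves a positive definite plane, its orthogonal line and a lattice in $\ker f/\Q e$. It therefore acts on this space through a finite group. The kernel of this action contains $U$ with finite index.

We turn to the linear case, and first prove that
\begin{equation}\label{notransvection}
1+e\otimes\ell\in\Delta\quad\Longrightarrow\quad\ell\in\Q f.
\end{equation}
Here $\ell(e)=0$, since the determinant is $1$. If $\ell\notin\Q f$, there is $\exp\nu(v)\in U$ with $\ell(v)\neq0$. It conjugates $1+e\otimes\ell$ to $1+e\otimes(\ell-\ell(v)f)$, contrary to Remark \ref{forms}.

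Let $\gamma\in\Delta_e$, and put $f'=\gamma f$ and $q'=\gamma q_0$. For $v\in\ker f'$, put $\nu'(v)=v\otimes f'-e\otimes q'(v,\cdot)$. Some power of $\exp\nu'(v)$ lies in $\gamma U\gamma^{-1}\subset\Delta$.

Suppose that $f'\notin\Q f$. Since $n\geq4$, there is $v\in\ker f\cap\ker f'$ with $v\notin\Q e$, and then $q_0(v,v)>0$. We compute
\[[\nu(v),\nu'(v)]=e\otimes\ell,\qquad\ell=q'(v,v)f-q_0(v,v)f'\notin\Q f.\]
This bracket commutes with $\nu(v)$ and $\nu'(v)$. So the commutator of $\exp m\nu(v)$ and $\exp m\nu'(v)$ is $1+m^2e\otimes\ell$. For suitable $m\geq1$ this contradicts (\ref{notransvection}).

Hence $f'=\sigma f$, and $\sigma=\pm1$ because $\gamma$ preserves $V_\Z$. For $v\in\ker f$, the maps $\nu(v)$ and $\sigma\nu'(v)$ agree on $V/\Q e$. So for suitable $m\geq1$, the element $\exp(m\nu(v))\exp(-m\sigma\nu'(v))$ lies in $\Delta$ and has the form $1+e\otimes\ell$. On $\ker f$ we have $\ell=m(\sigma q'-q_0)(v,\cdot)$. By (\ref{notransvection}), $q_0=\sigma q'$ on $\ker f$. Both forms are non-negative there, so $\sigma=1$.

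Thus $\Delta_e$ fixes $f$ and preserves the positive definite form on $P$, so it acts on $P$ through a finite group. An element which is trivial on $P$ acts on $V/\Q e$ as $1+v\otimes f$, with $v$ in a fixed lattice of $P$. The elements of $U$ give a sublattice of finite index. By (\ref{notransvection}), an element which is trivial on $V/\Q e$ has the form $1+c\,e\otimes f$. This proves the assertion about $\Delta_e$.

In both cases, every element of $\Delta_e$ has a unipotent power, and so is not loxodromic. By conjugation, the same holds for the stabilizer of any element of $\Delta e$. In the symplectic case, $e$ and $f$ have the same stabilizer. In the linear case, we apply the argument above to $V^*$ with the dual form of $q_0$, which exchanges the roles of $e$ and $f$.
\end{proof}

\subsection{Hyperplanes which cut a tile}
Let $X$ be a tile with Lorentz cone $(q,L,C)$. For $z\in V$ we put $\ell_z=q(z,\cdot)$, and for $z\in V^*$ we put $\ell_z=z$.

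\begin{lemma}\label{nocut}
If $z\in\Delta e$ or $z\in\Delta f$, then $\ell_z$ has no zero in $\ol X\cap C$.
\end{lemma}
\begin{proof}
We first show that, for any such $z$, the form $\ell_z$ cannot vanish on a rational subspace $E\subset L$ with the following property:
\begin{enumerate}
\item[($*$)] $E$ has dimension at least $3$ or is an anisotropic plane, and $C\cap E$ is non-empty and lies either in $X$ or in a wall bordering $X$.
\end{enumerate}
Indeed, as recalled in Subsection 2.1, some loxodromic $\gamma\in\Lambda(N)$ preserves $(q,L,C)$ and acts trivially on $E^\perp$. It fixes the marked cone of $X$. If $C\cap E\subset X$, it preserves the chamber $X$. If $E$ lies in a wall bordering $X$, it preserves that wall and its sides, and again it preserves $X$. So $\gamma\in\Gamma$. If $\ell_z$ vanished on $E$, then $\gamma$ would fix $\ell_z$, and hence $z$. This contradicts Lemma \ref{stabilizer}.

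Now suppose that $\ell_z$ has a zero in $C\cap W$, where $W$ borders $X$. As $W$ has property ($*$), the space $E=W\cap\ker\ell_z$ has dimension $d-1$. If $d\geq4$, then $E$ has property ($*$), which is a contradiction.

If $d=3$, the plane $E$ may be isotropic over $\Q$, and we shall replace $z$ by another element of $\Delta z$. For $z'$ in the space ($V$ or $V^*$) containing $z$, let $v(z')\in W$ be the vector dual to $\ell_{z'}|_W$. Put
\[F(z')=-\det(q|_W)\,q\big(v(z'),v(z')\big),\]
where the determinant, taken in a rational basis, is negative. Then $F$ is a rational quadratic form. If $F(z')>0$, then $W\cap\ker\ell_{z'}$ is a plane meeting $C$, whose determinant is $-F(z')$ modulo squares. This plane is anisotropic if $F(z')$ is not a rational square. So it suffices to find an element of $\Delta z$ at which $F$ is positive and not a square.

By (\ref{square}), a suitable $\Delta$-conjugate $\theta$ of a non-trivial element of $U$ satisfies
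\[\lim_{k\to\infty}k^{-2}\theta^kz'=\kappa(z')\,z\qquad\mbox{for all }z',\]
where $\kappa$ is a non-zero rational linear form. A lattice in $G(\R)$ acts minimally on every flag manifold of $G(\R)$ \cite[Lemma 8.5]{Mo}. So the orbit $\Lambda z$ is dense in projective space in the linear case, and in the quadric of isotropic lines in the symplectic case. The form $F$ takes negative values on these spaces. For the quadric, this is seen at $v+w$, where $v\in W$, $q(v,v)=-1$, and $w$ is a normal of $W$. Hence there is $z_1\in\Lambda z$ with $F(z_1)<0$ and $\kappa(z_1)\neq0$.

Since $F(z_1)$ is not a square, it is a quadratic non-residue modulo infinitely many primes. Choose such a prime $p$ for which $F$ and $\kappa$ have $p$-integral coefficients and $\kappa(z_1)$ is a unit. By property (1), there is $z_2\in\Delta z$ with $z_2\equiv z_1\pmod p$. In particular, $\kappa(z_2)\neq0$. Let $k$ tend to infinity through multiples of the order of $\theta$ modulo $p$. Then $F(\theta^kz_2)$ is a non-residue modulo $p$, while
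\[k^{-4}F(\theta^kz_2)\longrightarrow\kappa(z_2)^2F(z)>0.\]
So $\theta^kz_2$ is the required element for large $k$, and we have a contradiction also for $d=3$.

We have shown that $\ell_z$ has no zero in $C$ on any wall bordering $X$. If it had a zero in $X$, the connected set $C\cap\ker\ell_z$ would lie in $X$. Then $L\cap\ker\ell_z$ would have property ($*$), which is again impossible.
\end{proof}

\subsection{Proof of Theorem \ref{precise}}
Only property (3) remains. Let $g\in\Delta$. By Lemma \ref{nocut}, for every tile $X$ the form $q_X(ge,\cdot)$ has a constant non-zero sign on the convex set $\ol X\cap C$. For two neighbouring tiles, these forms agree on the common wall. So the sign is the same for all tiles, and one of the vectors $y=\pm ge$ satisfies (\ref{signs}). In the symplectic case, $y$ is isotropic because $e$ is.

By Lemma \ref{descent}, $y\in\ol X$ for some tile $X$. The form $gf$ vanishes at $y$, so $y\notin C$ by Lemma \ref{nocut}. As $y$ is primitive, it is a cusp. We have proved that
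\begin{equation}\label{orbit}
\Delta e\subset\Xi\cup-\Xi.
\end{equation}

We next show that, in the linear case, $\Delta$ contains no element $\tau=1+c\,e\otimes f$ with $c\neq0$. Choose $e'\in\Gamma e$ with $f(e')\neq0$; then $f(e')<0$ by Lemma \ref{thin}. For $k\in\Z$, the vector $\tau^ke'=e'+kcf(e')e$ would lie in $\mathcal C\cup-\mathcal C$ by (\ref{orbit}). As $f$ is negative on it, it would lie in $\mathcal C$. Then $\mathcal C$ would contain an affine line, contrary to Lemma \ref{thin}.

By Lemma \ref{stabilizer}, $U\cong\Z^{d-1}$ therefore has finite index in $\Delta_e$ in both cases. So for every $\xi\in\Delta e$, the stabilizer $\Delta_\xi$ is virtually $\Z^{d-1}$. By (\ref{orbit}) and Lemma \ref{lattice}, its subgroup $\Gamma_\xi$ contains a copy of $\Z^{d-1}$, and hence has finite index. By the same two statements, $\Gamma$ has finitely many orbits on $\Delta e$. Therefore
\[[\Delta:\Gamma]=\sum_{\xi\in\Gamma\backslash\Delta e}[\Delta_\xi:\Gamma_\xi]<\infty.\qed\]

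\subsection{Proof of Theorem \ref{maintheorem}}
The group $\Lambda$ is finitely generated, so its proper subgroup $\Gamma$ lies in a maximal subgroup $M$. By Theorem \ref{precise}, $\Gamma$ has finite index in $M$. Hence $M$ has infinite index in $\Lambda$. It is finitely presented, because lattices in $\mathrm{Isom}(\Hy^d)$ are.

To obtain infinitely many isomorphism classes, we vary $\cc_0$ and $e$. The translations at a parabolic fixed point of a lattice in $\mathrm{Isom}(\Hy^d)$ span a $\Q$-vector space of dimension $d-1$, which carries a positive definite form defined up to scale. A given lattice yields finitely many similarity classes of such spaces. Since $d\geq3$, Mostow-Prasad rigidity \cite{Mo,Pr} shows that this finite set depends only on the abstract commensurability class of the lattice. For $\Gamma$, it therefore depends only on the isomorphism class of $M$. It contains the class of $(P,q_0)$.

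In the linear case, $(P,q_0)$ can be any positive definite rational quadratic space of dimension $n-2\geq2$, up to scale, and there are infinitely many similarity classes of these. In the symplectic case, $P$ can be the orthogonal complement of any negative rational vector in the isotropic ternary space $\ker f/\Q e$, so its determinant takes infinitely many values modulo squares. Hence infinitely many isomorphism classes of $M$ occur.\qed

\begin{thebibliography}{MVW}
\bibitem[AGS]{AGS} M. Aka, T. Gelander, G. A. Soifer, Homogeneous number of free generators, J. Group Theory 17 (2014).
\bibitem[Ba]{Ba} S. A. Ballas, Thin subgroups isomorphic to Gromov--Piatetski-Shapiro lattices, Pacific J. Math. 309 (2020).
\bibitem[BL]{BL} S. A. Ballas, D. D. Long, Constructing thin subgroups of $\SL(n+1,\R)$ via bending, Algebr. Geom. Topol. 20 (2020).
\bibitem[BM]{BM} S. A. Ballas, L. Marquis, Properly convex bending of hyperbolic manifolds, Groups Geom. Dyn. 14 (2020).
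\bibitem[BMS]{BMS} H. Bass, J. Milnor, J.-P. Serre, Solution of the congruence subgroup problem for $\SL_n$ $(n\geq3)$ and $\Sp_{2n}$ $(n\geq2)$, Publ. Math. IH\'ES 33 (1967).
\bibitem[BHC]{BHC} A. Borel, Harish-Chandra, Arithmetic subgroups of algebraic groups, Ann. of Math. 75 (1962).
\bibitem[BT]{BT} C. Brav, H. Thomas, Thin monodromy in $\Sp(4)$, Compos. Math. 150 (2014).
\bibitem[Fi]{Fi} S. Filip, Uniformization of some weight 3 variations of Hodge structure, Anosov representations, and Lyapunov exponents, arXiv:2110.07533.
\bibitem[GGS]{GGS} T. Gelander, Y. Glasner, G. Soifer, Maximal subgroups of countable groups: a survey, in: Dynamics, Geometry, Number Theory, Univ. of Chicago Press, 2022.
\bibitem[GM]{GM} T. Gelander, C. Meiri, Maximal subgroups of $\SL(n,\Z)$, Transform. Groups 21 (2016).
\bibitem[GPS]{GPS} M. Gromov, I. Piatetski-Shapiro, Non-arithmetic groups in Lobachevsky spaces, Publ. Math. IH\'ES 66 (1988).
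\bibitem[JM]{JM} D. Johnson, J. J. Millson, Deformation spaces associated to compact hyperbolic manifolds, in: Discrete Groups in Geometry and Analysis, Progr. Math. 67, Birkh\"auser, 1987.
\bibitem[MS]{MS} G. A. Margulis, G. A. Soifer, Maximal subgroups of infinite index in finitely generated linear groups, J. Algebra 69 (1981).
\bibitem[MVW]{MVW} C. R. Matthews, L. N. Vaserstein, B. Weisfeiler, Congruence properties of Zariski-dense subgroups I, Proc. London Math. Soc. 48 (1984).
\bibitem[Mo]{Mo} G. D. Mostow, Strong Rigidity of Locally Symmetric Spaces, Ann. of Math. Studies 78, Princeton Univ. Press, 1973.
\bibitem[Pr]{Pr} G. Prasad, Strong rigidity of $\Q$-rank 1 lattices, Invent. Math. 21 (1973).
\bibitem[Sa]{Sa} P. Sarnak, Notes on thin matrix groups, in: Thin Groups and Superstrong Approximation, MSRI Publ. 61, Cambridge Univ. Press, 2014.
\bibitem[Si]{Si} S. Singh, Arithmeticity of four hypergeometric monodromy groups associated to Calabi-Yau threefolds, Int. Math. Res. Not. (2015).
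\bibitem[SV]{SV} S. Singh, T. N. Venkataramana, Arithmeticity of certain symplectic hypergeometric groups, Duke Math. J. 163 (2014).
\bibitem[SoV]{SoV} G. A. Soifer, T. N. Venkataramana, Finitely generated profinitely dense free groups in higher rank semi-simple groups, Transform. Groups 5 (2000).
\bibitem[Ve]{Ve} T. N. Venkataramana, On Zariski dense subgroups of arithmetic groups, J. Algebra 108 (1987).
\bibitem[We]{We} B. Weisfeiler, Strong approximation for Zariski-dense subgroups of semi-simple algebraic groups, Ann. of Math. 120 (1984).
\end{thebibliography}

\end{document}
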